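# Baranyai's theorem with prescribed factors: the wreath, Bailey–Stevens and hypergraph Oberwolfach conjectures for large order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a large regular quasirandom $k$-uniform hypergraph decomposes into any prescribed list of bounded-degree regular spanning hypergraphs with the correct total degree. The only further hypothesis is that each listed hypergraph has linearly many vertex pairs lying in exactly one edge. For every $k$ and all sufficiently large $n$, this proves the Baranyai–Katona wreath conjecture, the Bailey–Stevens and Kühn–Osthus conjectures on Hamilton decompositions, and the hypergraph Oberwolfach conjecture. For graphs the further hypothesis is automatic, and we solve a problem of Glock, Joos, Kim, Kühn and Osthus.

## 1. Introduction

Baranyai [4] proved that the complete $k$-uniform hypergraph ($k$-graph) $K_n^k$ decomposes into perfect matchings when $k\mid n$. His network-flow method has many descendants, including Bahmanian's construction of symmetric layer-rainbow cubes [2]. The method prescribes the *degrees* in each colour class. A long-standing problem is to prescribe the *isomorphism type* of each class.

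For $g\mid n$, let $C_g$ be the $k$-graph on $\mathbb Z_n$ whose edges are the intervals of length $k$ starting at multiples of $g$. A copy of $C_1$ is a *tight Hamilton cycle*, a copy of $C_{k-\ell}$ is a *Hamilton $\ell$-cycle*, and a copy of $C_{\gcd(n,k)}$ is a *wreath*.

**Theorem 1.** For all $k\ge2$ and $\Delta\ge 1$, the following hold for all sufficiently large $n$.

1. $K_n^k$ decomposes into wreaths.
2. If $n\mid\binom nk$, then $K_n^k$ decomposes into tight Hamilton cycles.
3. If $1\le\ell<k$, $(k-\ell)\mid n$ and $\frac n{k-\ell}\mid\binom nk$, then $K_n^k$ decomposes into Hamilton $\ell$-cycles.
4. If $n\mid\binom nk$, then $K_n^k$ decomposes into any list of $\binom nk/n$ spanning vertex-disjoint unions of tight cycles of length at least $2k-1$.
5. $K_n$ decomposes into any list of $n$-vertex regular graphs whose degrees lie in $[1,\Delta]$ and sum to $n-1$.

Part 1 was conjectured by Baranyai and by Katona (see [11, 16]), part 2 by Bailey and Stevens [3], and part 3 by Kühn and Osthus [15]. Part 4 contains the hypergraph Oberwolfach conjecture of Glock, Kühn and Osthus [11]. Part 5 is the problem raised in [9] and repeated in [14]. The first two conjectures were posed for all $n$; we prove them only for $n\ge n_0(k)$.

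**Previous results.** Ehard and Joos [8] proved that quasirandom $k$-graphs have *approximate* decompositions into bounded-degree hypergraphs. Joos, Kühn and Schülke [12] obtained approximate decompositions into cycle factors under a minimum codegree condition. Exact decompositions into factors consisting of copies of a fixed hypergraph follow from Keevash's work [13]. Cheng, Glock and Lane [6] recently extended Baranyai's theorem to regular Dirac hypergraphs; they list the Bailey–Stevens conjecture as open even for large $n$. For graphs, Glock, Joos, Kim, Kühn and Osthus [9] treated lists of separable graphs containing linearly many copies of one 2-factor, and Keevash and Staden [14] treated all lists of 2-factors.

All five parts follow from one theorem. A $k$-graph is *regular* if all its vertices have the same degree. A vertex pair is *private* if it lies in exactly one edge. For a family $\mathcal S$ of $(k-1)$-sets, put
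$$N_G(\mathcal S)=\{v:S\cup\{v\}\in G\text{ for all }S\in\mathcal S\}.$$
For $d\in(0,1]$, an $n$-vertex $k$-graph $G$ is *$(d,\xi,t)$-typical* if $|N_G(\mathcal S)|=(1\pm\xi)d^{|\mathcal S|}n$ whenever $|\mathcal S|\le t$.

**Theorem 2.** For all $k\ge2$, $\Delta\ge1$ and $\alpha>0$ there are $t,n_0$ and $\delta>0$ such that the following holds for $n\ge n_0$. Let $G$ be a regular $(d,\delta,t)$-typical $k$-graph on $n$ vertices, with $d\ge n^{-\delta}$. Let $F_1,\dots,F_N$ be regular $n$-vertex $k$-graphs, each with degree at most $\Delta$ and at least $\alpha n$ private pairs. If their degrees sum to the degree of $G$, then $G$ decomposes into copies of $F_1,\dots,F_N$.

The private-pair hypothesis cannot be omitted. For $n\equiv25\pmod{60}$, a spanning disjoint union of copies of $K_5^3$ has degree $6$, which divides $\binom{n-1}2$. It does not decompose $K_n^3$, because $3\nmid n-2$.

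*Proof of Theorem 1 from Theorem 2.* In a tight cycle of length at least $2k-1$, the two ends of any edge form a private pair. In a graph, every edge is a private pair. This gives parts 2, 4 and 5.

If $g$ divides both $k$ and $n$, then $C_g$ is $(k/g)$-regular and has at least $n/k$ private pairs. So it decomposes $K_n^k$ whenever $\frac kg\mid\binom{n-1}{k-1}$. For $g=\gcd(n,k)$ this divisibility follows from $\frac ng\binom{n-1}{k-1}=\frac kg\binom nk$, giving part 1.

For part 3, put $m=k-\ell$, $g=\gcd(k,m)$ and $\binom nk=Nn/m$. Then $\frac mg\binom{n-1}{k-1}=\frac kgN$, so the divisibility again holds. Finally, $C_g$ decomposes into $m/g$ rotations of $C_m$. ∎

**Method.** We overlay boundedly many $F_i$ so that the union contains small matchings that can be rearranged without changing its isomorphism type (§3). These matchings serve two purposes. They realise a flow network that absorbs every leftover with the right degrees (§4). They also let us make a random spanning copy exactly uniform on the edges of the host (§6).

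The outline of reserve, absorber, approximate decomposition and cover follows work on designs [7, 10, 13]. In particular, we adapt the ideas of omni-absorbers [7], transformers [5], regularity boosting [10], algebraic exchanges [13], and packing by successive random embeddings [1]. We use no theorem from those papers.

## 2. Preliminaries

We identify a $k$-graph with its edge set and write $S+v$ for $S\cup\{v\}$. The degree vector of $H$ is $\deg H=\sum_{e\in H}\mathbf 1_e$. Two vertices are *adjacent* if they share an edge, and distances refer to this relation. Implicit constants depend only on $k,\Delta,\alpha$, and $n$ is large. "Whp" means with probability $1-n^{-\omega(1)}$.

A multiset of sets of size at least $k$ in an $n$-set is *$\theta$-sparse* if each $(k-1)$-set lies in at most $\theta n$ of them. Each $j$-set, $0\le j<k$, then lies in at most $\theta n^{k-j}$ of them. Deleting an $o(d^t)$-sparse $k$-graph from a $(d,\xi,t)$-typical one increases $\xi$ by $o(1)$.

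Besides Chernoff–Hoeffding bounds and the integral max-flow min-cut theorem, we use these standard facts.

* **Birkhoff.** A doubly stochastic matrix is a convex combination of permutation matrices.
* **Hajnal–Szemerédi.** A graph of maximum degree less than $\chi$ has a proper $\chi$-colouring whose class sizes differ by at most one.
* **Expanders.** Every finite set carries a multigraph, of degree at most an absolute constant, in which each cut $(X,X^c)$ has at least $\min(|X|,|X^c|)$ edges.
* **Freedman.** For a martingale with increments at most $M$ in absolute value, the probability of deviating by $\lambda$ while the total conditional variance is at most $v$ is at most $2\exp(-\lambda^2/(2v+2M\lambda))$.

Freedman's inequality has the following consequence.

**(F)** For a sequence of nonnegative random variables bounded by $O(1)$, the probability that their conditional expectations sum to at most $\mu$ while the variables sum to more than $2\mu$ is $e^{-\Omega(\mu)}$.

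A **site** of order $r$ is a triple $(T,U,U')$ of disjoint sets with $|T|=k-2$ and $|U|=|U'|=r$. When discussing containment or sparseness, we identify it with $T\cup U\cup U'$. A **setting** of the site is a $k$-graph
$$\{T+u+\pi(u):u\in U\},$$
where $\pi:U\to U'$ is a bijection. An edge can be viewed as a site of order one.

A $k$-graph $F$ on $n$ vertices is **$(s,\beta)$-flexible** if it is regular and has at least $\beta n$ disjoint sites of order $s$ such that:

* no edge meets two of these sites;
* $F$ induces exactly a setting on each of them;
* replacing these settings by arbitrary settings gives a $k$-graph isomorphic to $F$.

## 3. Creating flexibility

**Lemma 3.** Given $k,\Delta,\alpha$ and $s\ge2$, there are $\beta>0$ and $M$ such that, for large $n$, any list $F_1,\dots,F_N$ as in Theorem 2 has the following property. All but at most $M$ members can be divided into groups of size at most $M$, so that for each group some edge-disjoint union of copies of its members, on $n$ vertices, is $(s,\beta)$-flexible.

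*Proof.* Each member has $\Omega(n)$ vertices lying in private pairs. The link $\{e-x:x\in e\}$ of such a vertex $x$ has a vertex of degree one, and there are boundedly many possible links.

Hence each member has a *type* $L$ and $\Omega(n)$ *centres*, at pairwise distance at least four, whose links are labelled copies of $L$. Here $L$ is a $(k-1)$-graph on $[q]$, with $q<k\Delta$, in which vertex $1$ lies in exactly one edge $T_0+1$. No edge meets the closed neighbourhoods of two centres.

Fix a prime $\ell>\max(k\Delta,s)$. Form groups of $\ell^{k-1}$ members of the same type, leaving boundedly many over. Index one group as $(F_P)$, where $P$ ranges over the polynomials over $\mathbb F_\ell$ of degree at most $k-2$.

In a target set of size $n$, reserve $\lceil\beta'n\rceil$ disjoint *gadgets*, with $\beta'>0$ small. A gadget consists of $[q]\times\mathbb F_\ell$ and further vertices $u_1,\dots,u_s,a_1,\dots,a_s$. For each gadget and each $P$, take unused centres $x_1,\dots,x_s$ of $F_P$, and map
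$$x_j\mapsto u_j,\qquad \text{neighbour $i$ of }x_j\mapsto\bigl(i,P(i)+j\,i^{k-1}\bigr).$$
These images are distinct. By interpolation, the links of $u_j$ over all $P$ partition the blow-up $L^*$ of $L$ with parts $\{i\}\times\mathbb F_\ell$.

For each $j$ there is a unique $P_j$ such that $P_j+jX^{k-1}$ vanishes on $T_0+1$. In $F_{P_j}$, redirect neighbour $1$ of $x_j$ to $a_j$. With $T=T_0\times\{0\}$, the combined link of $u_j$ becomes
$$\bigl(L^*\setminus\{T+(1,0)\}\bigr)\cup\{T+a_j\}.\tag{1}$$
For each $P$, fill all gadget vertices not yet used by $F_P$ with further unused centres of $F_P$.

Every edge mapped so far lies in the closed neighbourhood of some $x_j$. Those containing $x_j$ have distinct images by construction. Any other such image either contains $a_j$, which forces $P=P_j$, or consists of $k$ points on the graph of $P+jX^{k-1}$, which determine $P$. So no two images coincide.

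Extend the maps to bijections, minimising the number of coincidences between edge images. Suppose that an image edge of $F_P$ is repeated. It contains a vertex $z$ outside the gadgets. Choose $z'$ outside the gadgets at distance at least three from $z$ in the union, and transpose $z,z'$ in the image of $F_P$. None of the changed edges now coincides with another edge, contradicting minimality. (This is the Sauer–Spencer switching argument.) Thus the union is edge-disjoint, and it is regular.

On the site $(T,\{u_j\},\{a_j\})$ the union induces exactly the edges $T+u_j+a_j$. Indeed, edges through $u_j$ are given by (1), and an edge inside a gadget contains at most one $a_j$. Also by (1), permuting the $u_j$ changes this setting to any other and preserves the rest of the union. Since degrees are bounded, we can keep a constant proportion of the sites so that no edge meets two of them. ∎

## 4. An absorber made of sites

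Let $\Sigma$ be a multiset of sites and $Z$ a $k$-graph. We say that $(\Sigma,Z)$ **absorbs** a $k$-graph $H$, edge-disjoint from $Z$, if one can choose a setting of every site in $\Sigma$ so that the chosen settings partition $Z\cup H$. In this section we may create new vertices freely. They will be mapped into the host in §5.

**Lemma 4.** If $\deg H_0=\deg H_1$, then some $(\Sigma,Z)$ absorbs both $H_0$ and $H_1$. Every edge of $Z$ contains a new vertex, and the old vertices of each site lie in a single edge of $H_0\cup H_1$.

*Proof.* A *fresh walk* between two $j$-sets $X,X'$ is formed as follows. Take new vertices $w_1,\dots,w_j$. Replace the elements of $X$ one at a time by $w_1,\dots,w_j$, and then replace $w_1,\dots,w_j$, in this order, by the elements of $X'$. The interior sets of the walk are distinct, and each contains some $w_i$.

Pair the edges of $H_0$ with those of $H_1$, and join each pair by a fresh walk. For each step $S+u\to S+v$, record an arc $u\to v$. Since $\deg H_0=\deg H_1$, these arcs decompose into directed cycles. Give each cycle its own new $(k-1)$-set $S^*$.

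For each step $S+u\to S+v$, take a fresh walk $S=S_0,\dots,S_{2k-2}=S^*$ to the set of its cycle. For each $i\ge1$, include the site of order two whose settings are
$$\{S_{i-1}+u,\ S_i+v\}\quad\text{and}\quad\{S_{i-1}+v,\ S_i+u\}.$$

Choose all first settings, or all second settings. In either case, each edge $S_i+u$ and $S_i+v$ with $0<i<2k-2$ is covered once. So is $S^*+w$ for each vertex $w$ of the corresponding cycle, and so is each interior edge of the walks from $H_0$ to $H_1$. These distinct edges form $Z$. The other covered edges form $H_0$ in the first case and $H_1$ in the second.

The old vertices of a site lie in $S+u+v$, and hence in one of the two paired edges. ∎

**Lemma 5.** For every $k$-graph $H$ without isolated vertices and every $H_0\subseteq H$, some $(\Sigma,Z)$ absorbs all $H'\subseteq H$ with $\deg H'=\deg H_0$. Every edge of $Z$ contains a new vertex, and the old vertices of each site lie in a single edge of $H$.

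*Proof.* Take a new $(k+1)$-set $W$ and a $(k-1)$-subset $W_0$. Let
$$\mathcal B=\tbinom Wk\cup\{W_0+v:v\in V(H)\}.$$
The vectors $\mathbf 1_f$, $f\in\mathcal B$, are linearly independent. Their integer span contains $k\mathbf 1_w=\sum_{f\in\binom Wk}\mathbf 1_f-k\mathbf 1_{W-w}$ for each $w\in W$. It therefore contains $\mathbf 1_e=\sum_{v\in e}\mathbf 1_{W_0+v}-k\mathbf 1_{W_0}$ for each $e\in H$. Write $\mathbf 1_e=\sum_f c_{ef}\mathbf 1_f$.

For each $f\in\mathcal B$, write $f=T+u+u'$ and take new sets $U,U'$ of the same large size. Call $(T,U+u,U'+u')$ the *large site* of $f$ and $(T,U,U')$ its *small site*. Choose $\sum_e|c_{ef}|$ pairs $(P^+,P^-)$, where $P^+$ is a setting of the large site and $P^-$ is a setting of the small site. By Hall's theorem we can choose all these settings edge-disjoint and avoiding $f$. Each pair satisfies $\deg P^+-\deg P^-=\mathbf 1_f$.

Allocate $|c_{ef}|$ of these pairs to $e$. Let $H_e^+$ be the union of its settings $P^+$ with $c_{ef}>0$ and its settings $P^-$ with $c_{ef}<0$. Let $H_e^-$ be the union of its other settings. Then $\deg H_e^+=\deg H_e^-+\mathbf 1_e$. Apply Lemma 4 to $H_e^+$ and $H_e^-\cup\{e\}$, with separate new vertices for each $e$. Let $Z$ consist of the resulting sets $Z$ and all the chosen settings $P^\pm$.

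Given $H'$, absorb $H_e^-\cup\{e\}$ for $e\in H'$, and $H_e^+$ for $e\notin H'$. Exactly one member of each pair remains uncovered. For a given $f$, the number of remaining members $P^+$ is
$$\sum_{e\in H'}c_{ef}+\sum_{e\in H}\max(-c_{ef},0).$$
By linear independence, this depends only on $\deg H'=\deg H_0$. Add this many copies of the large site of $f$ to $\Sigma$, and the complementary number of copies of its small site. They cover the remaining members.

The large and small sites, and the edges of the $P^\pm$, each contain at most one vertex of $H$. Together with Lemma 4, this gives the last assertion. ∎

For the rest of this section, $|V|=n$, $p=n^{-a}$ for a fixed $a\in(0,1)$, and $R$ is a $2p$-sparse $k$-graph on $V$.

Consider the free abelian group with a symbol $[e]$ for each $k$-element multiset $e$ of $V$, and a symbol $\langle u,v\rangle=-\langle v,u\rangle$ for each pair of distinct vertices. Define a homomorphism $\nu$ to $\mathbb Z^V$ by
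$$\nu[e]=\mathbf 1_e\ \text{(with multiplicities)},\qquad \nu\langle u,v\rangle=\mathbf 1_v-\mathbf 1_u.$$
A *relation* is a sum of at most $k+2$ signed symbols that lies in $\ker\nu$.

**Lemma 6.** There is a list of relations, with each vertex occurring in $O(\sqrt p\,n^{k-1}\log^5n)$ of them, such that every element $z=\sum_{e\in R}z_e[e]$ of $\ker\nu$ with $z_e\in\{0,\pm1\}$ is the sum of a sublist.

*Proof.* Choose $h$ with $\sqrt p\,n/2<2^h\le\sqrt p\,n$, and identify some $Q\subseteq V$ with the cube $\{0,1\}^h$. Fix $\pi:V\to Q$ that is the identity on $Q$ and has fibres of size $O(p^{-1/2})$.

The *canonical path* from $x$ to $y$ in $Q$ corrects the coordinates in order. Let $\gamma(x,y)$ be the sum of its oriented edge symbols. For uniformly random $y$ and fixed $w\in Q$,
$$\sum_{x\in Q}\Pr(w\text{ lies on the path from $x$ to }y)\le h+1.\tag{2}$$
Indeed, the position after treating $i$ coordinates equals $w$ with probability $2^{-i}$ for $2^i$ choices of $x$, and with probability zero for the others.

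*Moving to the cube.* As in Valiant's randomised routing, choose $y(e)\in Q$ independently and uniformly for each $e\in R$. Move the elements $v$ of $e$, one at a time, first to $\pi(v)$ and then along the canonical path to $y(e)$. A move $u\to u'$ that changes the multiset $e'$ to $e''$ gives the relation $[e']-[e'']+\langle u,u'\rangle$. List all these relations with both signs.

By (2) and Chernoff's bound, we can fix the $y(e)$ so that each vertex is visited for $O(h\sqrt p\,n^{k-1})$ edges $e$. Each $e$ contributes $O(h)$ relations.

For every $e$, subtract from $z$ the sum of the relations of $e$ multiplied by $z_e$. Call the result $z'$. For $v\notin Q$, the only symbol containing $v$ that can remain is $\langle v,\pi(v)\rangle$, and its coefficient vanishes because $\nu z'=0$. Thus $z'$ involves only *cube symbols*: the symbols $[x^k]$, where $x^k$ denotes $k$ copies of $x\in Q$, and $\langle x,x'\rangle$ for cube edges $xx'$. Its coefficients are $O(h\sqrt p\,n^{k-1})$.

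*Cancelling in the cube.* The *cube relations* are the boundaries of squares and the elements $[x'^k]-[x^k]-k\langle x,x'\rangle$ for cube edges $xx'$. Each vertex occurs in $O(h^2)$ of them. For $y\in Q$, define a linear map by
$$\Phi_y[x^k]=[y^k]-k\gamma(x,y),\qquad \Phi_y\langle x,x'\rangle=\gamma(x,y)-\gamma(x',y).$$
It is the composition of $\nu$ with $w\mapsto\frac1k(\sum_xw_x)[y^k]-\sum_xw_x\gamma(x,y)$, so it vanishes on $\ker\nu$.

For $\tau=[x^k]$ or $\langle x,x'\rangle$, the element $\tau-\Phi_y\tau$ is a signed sum of distinct cube relations, each meeting the canonical path from $x$ to $y$. In the first case, telescope along that path. In the second, the paths from $x$ and $x'$ run in parallel until they merge, and so bound a ladder of squares.

Each $y$ therefore gives a representation $z'=\sum_\tau z'_\tau(\tau-\Phi_y\tau)$ in cube relations. Average over $y$. By (2), the averaged coefficients are $O(h^3\sqrt p\,n^{k-1})$.

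Round these coefficients down. The remainder is an integral element of $\ker\nu$, in cube symbols, with $\ell^1$-norm $O(h^22^h)$. Represent it using any one $y$. This changes each coefficient by $O(h^2\sqrt p\,n)$. It thus suffices to list each cube relation $O(h^3\sqrt p\,n^{k-1})$ times with each sign. ∎

**Proposition 7.** There are $s\ge2$ and $t_0$, depending only on $k$, with the following property. For every $R_0\subseteq R$, some $(\Sigma,Z)$, on $V$ together with new vertices, absorbs every $R'\subseteq R$ with $\deg R'=\deg R_0$. Moreover:

1. all sites have order at most $s$, and every edge of $Z$ contains a new vertex;
2. each new vertex lies in at most $t_0$ sites and at most $t_0$ edges of $Z$;
3. each $I\subseteq V$ with $|I|<k$ lies in at most $p^{0.4}n^{k-|I|}$ sites.

*Proof.* A *wire of type $\tau$* is a pair $(P^+,P^-)$ of edge-disjoint $k$-graphs with $\deg P^+-\deg P^-=\nu\tau$, constructed with its own new vertices as follows.

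* For $\tau=\langle u,v\rangle$, take a new $(k-1)$-set $S$, and put $P^+=\{S+v\}$ and $P^-=\{S+u\}$.
* For $\tau=[v_1,\dots,v_k]$, take a $k\times(k-1)$ array of new vertices. Let $P^-$ consist of the columns, and $P^+$ of the rows, with $v_i$ added to row $i$.

Each wire edge has at most one vertex in $V$.

We build a network of nodes joined by directed wires. The head of a wire *owns* $P^+$ and its tail owns $P^-$. Reversing the wire transfers the degree vector $\nu\tau$ from the old head to the old tail.

Create a node for each relation in the list of Lemma 6. For each of its terms $\pm\tau$, create a *terminal of type $\tau$*, joined to the relation node by a wire of type $\tau$. Direct this wire towards the terminal if the sign is positive, and away from it otherwise.

For each $e\in R$, create a further terminal of type $[e]$. It initially owns $e$ if and only if $e\in R_0$.

Finally, put an expander on the terminals of each type $\tau$. Replace each expander edge by two oppositely directed wires of type $\tau$.

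*Claim.* If $\deg R'=\deg R_0$, we can let the terminal of each $e\in R$ own $e$ exactly when $e\in R'$, and reverse some wires, so that the edges owned by each node have their initial degree vector.

To see this, write $\sum_{e\in R'}[e]-\sum_{e\in R_0}[e]$ as the sum of a sublist. Reverse all wires at the corresponding relation nodes. Their degree vectors are unchanged, since relations lie in $\ker\nu$. After also changing the ownership of $R$, each terminal of type $\tau$ has gained $0$ or $\pm1$ times $\nu\tau$. These multipliers sum to zero, by comparing coefficients of $\tau$. By expansion and the max-flow min-cut theorem, an integral flow of absolute value at most one on each expander edge cancels the gains. Reversing the corresponding wires proves the claim.

For a node $x$, let $H_x$ consist of all edges of its incident wires, together with $e$ if $x$ is the terminal of $e\in R$. Its size is bounded in terms of $k$. Apply Lemma 5 to $H_x$ and the subgraph initially owned by $x$, using separate new vertices for each node. Up to isomorphism only finitely many instances occur, which gives $s$ and $t_0$.

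Let $\Sigma$ consist of all the resulting sites. Let $Z$ consist of all the resulting sets $Z$ and all wire edges. The claim gives the absorbing property.

A site meets $V$ in at most one vertex, unless it comes from the terminal of some $e\in R$ and meets $V$ inside $e$. Hence a set $I$ with $2\le|I|<k$ lies in $O(pn^{k-|I|})$ sites. By Lemma 6, a set $I$ with $|I|\le1$ lies in $O(\sqrt p\,n^{k-|I|}\log^5n)$ sites. This proves property 3. ∎

## 5. Embeddings

Fix $s,t_0$ from Proposition 7 and $\beta,M$ from Lemma 3. Put
$$D=M\Delta+2,\qquad t=2D+4k+t_0,\qquad c=\frac1{100kt}.$$
From now on, *flexible* means $(s,\beta)$-flexible of degree at most $D-2$. We omit $t$ from the notation for typicality. All hosts have vertex set $V$, with $|V|=n$.

**Lemma 8.** For every $\varepsilon>0$ there is $\xi>0$ such that the following holds. Let $G$ be $(d,\xi)$-typical with $d\ge n^{-c}$, and let $F$ be an $n$-vertex $k$-graph of maximum degree at most $D$. Let $Y\subseteq V(F)$ contain no edge, with $|Y|\le d^{2D}n/\log n$, and let $\phi_0:Y\to V$ be injective.

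Then there is a random embedding $\phi$ of $F$ in $G$ extending $\phi_0$ with the following properties. For every $X\subseteq V(F)\setminus Y$ whose vertices are at pairwise distance at most two, and every injection $\psi:X\to V$:

(a) $\Pr(\phi|_X=\psi)=O\bigl((d^Dn)^{-|X|}\bigr)$;

(b) if $Y=\emptyset$ and $\psi$ embeds $F[X]$ in $G$, then $\Pr(\phi|_X=\psi)=(1\pm\varepsilon)d^{-|F[X]|}n^{-|X|}$.

*Proof.* **Blocks.** By the Hajnal–Szemerédi theorem, divide $V(F)\setminus Y$ into $\chi=kD$ almost equal *levels*, none containing adjacent vertices. Put $m=\lceil n^{0.9}\rceil$ and $b=n/(\chi m)$. We divide each level into $m$ *blocks* so that:

* (B1) vertices at distance at most four lie in different blocks;
* (B2) between any two blocks there is at most one adjacent pair;
* (B3) each block has size between $b/2$ and $2b$, and contains $o(d^{2D}b)$ neighbours of $Y$.

To do so, place the vertices one at a time. Each chooses uniformly among the blocks of its level that preserve (B1) and (B2). Stop if a block exceeds size $2b$. At each step $O(b)$ blocks are forbidden.

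A given block $B$ is forbidden at only $O(b^2)$ steps. Indeed, the vertex being placed must be within distance four of $B$, or adjacent to a block adjacent to $B$. So the conditional probabilities of joining $B$ sum to at most $(1+o(1))b$, and to $(1+o(1))b$ if we do not stop. Over neighbours of $Y$ they sum to $O(d^{2D}b/\log n)$. Freedman's inequality shows that whp we do not stop and (B3) holds. Fix such blocks.

Partition $V\setminus\phi_0(Y)$ uniformly at random into sets $V_B$ with $|V_B|=|B|$. Whp,
$$|N_G(\mathcal S)\cap V_B|=(1\pm2\xi)d^{|\mathcal S|}|B|\quad\text{for all $B$ and all }|\mathcal S|\le2D.\tag{3}$$
Abort if this fails.

**The process.** Order $Y$ first, followed by the blocks in order of level. For $x\in B$, let $r(x)$ be the number of edges $f$ with last vertex $x$. Let $\mathcal S_x$ be the family of their sets $\phi(f-x)$, and put $C_x=N_G(\mathcal S_x)\cap V_B$.

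Take constants $\xi=\varepsilon_0\ll\varepsilon_1\ll\dots\ll\varepsilon_\chi\ll\varepsilon$. For a block $B$ of level $i$, choose a random bijection $B\to V_B$, with $\phi(x)\in C_x$ for all $x$, such that
$$\Pr(\phi(x)=v\mid\text{past})=\frac{1\pm\varepsilon_i}{d^{r(x)}|B|}\qquad(x\in B,\ v\in C_x).\tag{4}$$
Abort if no such distribution exists.

A *test* at a vertex $y$ is an event $\phi(y)\in N_G(\mathcal T)$, where $\mathcal T$ is determined by the past, is disjoint from $\mathcal S_y$, and satisfies $|\mathcal T|+r(y)\le2D$. If $y$ has level $i$, then (3) and (4) give
$$\Pr(\text{test passes}\mid\text{past})=(1\pm2\varepsilon_i)d^{|\mathcal T|}.\tag{5}$$

**Whp there is no abort.** Fix a partition satisfying (3), a block $B$ of level $i$, and $W\subseteq V_B$ of size one or two. Suppose $x\in B$ has no neighbour in $Y$. Then $W\subseteq C_x$ if and only if each earlier neighbour $y$ of $x$ passes the test with
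$$\mathcal T=\{\phi(f-x-y)+w:\ w\in W,\ f\text{ has last two vertices }y,x\}.$$
These sets are distinct and lie outside $\mathcal S_y$, because $W$ is still unused. The tests for $x$ involve $|W|r(x)$ sets in total.

By (B2), the tests for all such $x\in B$ occur in different blocks. By (5), their outcomes can be coupled from above and below with independent coins. (After an earlier abort, use coins for the remaining tests.) Hoeffding's inequality shows that whp, if $B$ is reached,
$$\sum_{x\in B}d^{-|W|r(x)}\mathbf 1[W\subseteq C_x]=(1+O(\varepsilon_{i-1}))|B|.\tag{6}$$
Here we used $bd^{4D}\ge n^{0.05}$. The neighbours of $Y$ contribute $o(b)$ by (B3).

Put $a(x,v)=\mathbf 1[v\in C_x]/|C_x|$. This matrix has row sums one. By (6), its column sums are $1-z(v)$ with $z(v)=O(\varepsilon_{i-1})$, and $\sum_vz(v)=0$. Also by (6),
$$\kappa(v,w):=|B|\sum_xa(x,v)a(x,w)\ge\tfrac12\qquad(v\ne w).$$
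Define
$$a'(x,v)=a(x,v)\Bigl(1+\sum_{w\ne v}a(x,w)\frac{z(v)-z(w)}{\kappa(v,w)}\Bigr).$$
The row sums are unchanged, by antisymmetry. Column $v$ gains $\sum_w(z(v)-z(w))/|B|=z(v)$. So $a'$ is doubly stochastic, and $a'=(1+O(\varepsilon_{i-1}))a$ entrywise. Birkhoff's theorem gives (4).

Thus whp the process succeeds. Let $\phi$ be its output conditioned on success. This conditioning changes probabilities by $n^{-\omega(1)}$.

**The estimates.** By (B1), the vertices of $X$ and their neighbours outside $Y$ lie in distinct blocks. Let $B(x)$ be the block of $x$. The probability that $\psi(x)\in V_{B(x)}$ for all $x\in X$ is at most $(1+o(1))\prod_x(|B(x)|/n)$, with asymptotic equality if $Y=\emptyset$. Together with (4), this gives (a).

For (b), condition on such a partition satisfying (3). Consider each edge $f\not\subseteq X$ whose last vertex lies in $X$. At the last vertex $y$ of $f\setminus X$, require
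$$\phi(f\setminus X)\cup\psi(f\cap X)\in G.$$
The requirements at $y$ form a test, because their $(k-1)$-sets are distinct and each contains a vertex reserved for a later block. There are $\sum_{x\in X}r(x)-|F[X]|$ requirements in all.

These tests are necessary for $\phi|_X=\psi$. If all earlier tests pass and the earlier vertices of $X$ have their prescribed images, then $\psi(x)\in C_x$. Multiplying (4) and (5) in block order gives conditional probability $(1+O(\varepsilon_\chi))d^{-|F[X]|}\prod_x|B(x)|^{-1}$. This proves (b). ∎

Fix $\varepsilon>0$ small enough for Lemma 12 below, and then fix $\xi\ll\varepsilon$ for which Lemma 8 holds.

**Lemma 9.** Let $G$ be $(d,\xi/2)$-typical, and let $n^{-c}\le\theta\le d^{4kt}/\log^4n$. Let $\Sigma$ be a $\theta$-sparse multiset of sites on $V$ of order at most $s$. Let $\mathcal F$ be a list of at most $3\sqrt\theta\,n^{k-1}$ $k$-graphs on $n$ vertices, of maximum degree at most $D$, at least $\sqrt\theta\,n^{k-1}$ of which are flexible.

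Then there is a $(d^t/\log n)$-sparse $A\subseteq G$ such that, for every choice of settings of $\Sigma$, the multiset union of $A$ and these settings decomposes into copies of the members of $\mathcal F$.

*Proof.* Assign the sites greedily to flexible members, so that each member receives at most $\lceil2\sqrt\theta\,n\rceil$ pairwise disjoint sites. This is possible: at most $\sqrt\theta\,n^{k-1}/2$ members become full, and each site meets $O(\theta n^{k-1})$ others.

In a member $F$, use a separate flexible site for each assigned site. If the assigned site has order $r$, select $r$ edges of the flexible site's setting. Map the site they span onto the assigned site, respecting its three parts, and delete these $r$ edges. This defines $\phi_0$ on a set $Y$ of size $O(\sqrt\theta\,n)$ that now contains no edge. Members with no assigned site have $Y=\emptyset$.

Embed the resulting $k$-graphs successively, applying Lemma 8 to the unused part of $G$. Continue while the set $A$ of used edges is $(d^t/\log n)$-sparse, so that the host remains $(d,\xi)$-typical.

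Fix a $(k-1)$-set $S$. For nonempty $I\subseteq S$, there are $O(\theta n^{k-|I|})$ pairs $(F,f)$, with $f$ an edge of $F$, such that $I\subseteq\phi_0(f\cap Y)$. This holds because $f$ meets only one site. For $I=\emptyset$ there are $O(\sqrt\theta\,n^k)$ pairs. By Lemma 8(a), the conditional expectations of the numbers of used edges containing $S$ sum to at most
$$\sum_{I\subseteq S}O\bigl(\sqrt\theta\,n^{k-|I|}(d^Dn)^{-(k-1-|I|)}\bigr)=O(\sqrt\theta\,d^{-kD}n)=O(d^tn/\log^2n).$$
By (F), whp $A$ stays sparse and all members are embedded. By flexibility, any settings of the assigned sites complete each image to a copy of its member. ∎

**Lemma 10.** In Proposition 7, suppose that $R\subseteq G$, where $G$ is $(d,\xi)$-typical and $d\ge p^{1/(100kt)}$. Then there is a pair $(\Sigma,Z)$ on $V$ with the same absorbing property, such that all sites have order at most $s$, $Z\subseteq G\setminus R$, and both $\Sigma$ and $Z$ are $p^{1/3}$-sparse.

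*Proof.* Take the pair from Proposition 7. Fix $V$ pointwise and map the new vertices into $V$ one at a time. Choose each image uniformly subject to two conditions:

* the map is injective on the union of the sites through any one new vertex;
* the completed edges of $Z$ have distinct images in $G\setminus R$.

Stop if some $(k-1)$-set lies in more than $p^{1/3}n$ partial images of sites.

Before stopping, typicality gives at least $d^tn/2$ choices that send the newly completed edges into $G$. The first condition excludes $O(1)$ choices and ensures that these edges have distinct images. Every edge of $Z$ lies in a site, so avoiding $R$ and earlier edges excludes $O(p^{1/3}n)$ choices. At least $d^tn/3$ choices remain.

We show by induction on $j<k$ that whp every $j$-set $I$ lies in $O(d^{-tj}p^{0.4}n^{k-j})$ partial images throughout. The case $j=0$ and the initial counts follow from Proposition 7.

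A site can acquire $I$ only if its image already contains $I-v$ for some $v\in I$ and its next vertex is mapped to $v$. Each site has $O(1)$ such opportunities, each of probability at most $3/(d^tn)$. Each step affects $O(1)$ sites. The inductive hypothesis and (F) complete the step.

Since $d^{-tk}p^{0.4}\le p^{0.39}$, whp the process does not stop, and the images of $\Sigma$ and $Z$ are $O(p^{0.39})$-sparse. The map is injective on each site and maps $Z\cup R$ injectively, so the absorbing property is preserved. ∎

## 6. Approximate decomposition

The absorber perturbs the host by much more than the leftover that we can tolerate. We overcome this by using random copies whose edge probabilities are exactly uniform.

Let $G$ be $(d,\xi)$-typical with $d\ge n^{-c}$. A *switch* is a tuple $\sigma=(T,u,v,a,b)$ of $k+2$ distinct vertices, with $T$ an ordered $(k-2)$-set, such that all four edges in
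$$\partial\sigma=(T+u+a)+(T+v+b)-(T+u+b)-(T+v+a)$$
belong to $G$. We regard $\partial\sigma$ as a vector in $\mathbb R^G$. The number of switches is $N_{\rm sw}=(1+O(\xi))d^4n^{k+2}$.

**Lemma 11.** If $z\in\mathbb R^G$ satisfies $\sum_{e\ni v}z(e)=0$ for every $v$, then $z=\sum_\sigma x_\sigma\partial\sigma$ with $|x_\sigma|=O(\|z\|_\infty|G|/N_{\rm sw})$.

*Proof.* For $w\in\mathbb R^G$, let $\rho$ be the average of $|w\cdot\partial\sigma|$ over all switches. We find $g:V\to\mathbb R$ such that
$$\mathbb E_{e\in G}\Bigl|w(e)-\sum_{v\in e}g(v)\Bigr|=O(\rho).\tag{7}$$
This gives $w\cdot z=O(\|z\|_\infty|G|\rho)$ for every $w$. The maximum of $w$ on the convex set $\{\sum x_\sigma\partial\sigma:|x_\sigma|\le\lambda\}$ is $\lambda N_{\rm sw}\rho$, so the lemma then follows by separation.

Write $A\approx B$ if $\mathbb E|A-B|=O(\rho)$. We use two observations.

First, let $J$ have at most $4k$ vertices and $4k$ edges. The restriction of a uniformly random embedding of $J$ in $G$ to an *induced* subgraph is within a constant factor of uniform. This follows by counting extensions one vertex at a time.

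Second, suppose that in a family of sets, for any two members, at least half of all members are disjoint from both. Then the mean absolute deviation of a function on the family is at most four times its mean absolute difference over disjoint pairs. To see this, compare any two members through a third that is disjoint from both. This applies to $G$, and to each common link $G_{uv}=\{S:S+u,S+v\in G\}$.

Let $h(u,v)$ be the mean of $w(S+u)-w(S+v)$ over $S\in G_{uv}$, with $h(u,u)=0$. Randomly embed the $k$-graph on $u,v,y_1,\dots,y_{3k-3}$ with edges $S+u$ and $S+v$, where $S$ runs over the intervals of $k-1$ consecutive $y_i$. Two consecutive intervals, together with $u,v$, induce a switch. The first and last intervals, together with $u,v$, induce just their four edges. Telescoping and the two observations give
$$w(S+u)-w(S+v)\approx h(u,v)\tag{8}$$
for uniformly random $(S,u,v)$ with $S\in G_{uv}$ and $u\ne v$.

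Apply (8) to three random edges $S+u,S+v,S+y$. This gives $h(u,v)\approx h(u,y)-h(v,y)$ for random distinct $u,v,y$; equality holds if $y\in\{u,v\}$. Averaging over $y$ gives $h(u,v)\approx g(u)-g(v)$, where $g(u)=\mathbb E_yh(u,y)$.

Thus $w'(e)=w(e)-\sum_{v\in e}g(v)$ satisfies $w'(S+u)\approx w'(S+v)$. Telescope along a random tight path on $3k$ vertices, whose two end edges form an induced subgraph. The two observations give $w'(e)\approx\mathbb Ew'$. Adding $\mathbb Ew'/k$ to $g$ proves (7). ∎

**Lemma 12.** Suppose in addition that $G$ is regular and $F$ is flexible. There is a random copy of $F$ in $G$ that contains each edge with probability exactly $|F|/|G|$. It contains any two given distinct intersecting edges with probability $O(d^{-D(k+1)}n^{-k})$.

*Proof.* In each flexible site, select two edges of the setting and order their vertices as a tuple $(T,u,v,a,b)$. Add the other setting of this site of order two. The resulting $k$-graph $F^+$ has maximum degree at most $D$. Embed it by Lemma 8, with $Y=\emptyset$. Keeping one of the two settings at each selected site gives a copy of $F$.

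First make these choices by fair coins. By Lemma 8(b), each $e\in G$ is used with probability $\mu(e)=(1\pm2\varepsilon)|F|/|G|$. Since $F$ and $G$ are regular, $z=|F|/|G|-\mu$ has zero sum at every vertex. Lemma 11 gives $z=\sum x_\sigma\partial\sigma$ with $|x_\sigma|=O(\varepsilon n/N_{\rm sw})$.

Let $\lambda_\sigma$ be the expected number of selected tuples mapped to $\sigma$. Each tuple induces exactly four edges of $F^+$, so Lemma 8(b) gives $\lambda_\sigma\ge\beta n/(2N_{\rm sw})$. As $\varepsilon$ is small, $|x_\sigma|\le\lambda_\sigma/2$.

Now, when a tuple is mapped to $\sigma$, keep the two positive edges of $\partial\sigma$ with probability $1/2+x_\sigma/\lambda_\sigma$, and otherwise keep the two negative edges. This adds exactly $z$ to the edge probabilities.

Finally, $F^+$ has $O(n)$ pairs of distinct intersecting edges, each spanning at least $k+1$ vertices. Lemma 8(a) gives the last assertion. ∎

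**Lemma 13.** Let $G_0$ be regular and $(d,\xi/2)$-typical, with $d>2n^{-c}$. Let $\mathcal F$ be a list of flexible $k$-graphs whose degrees sum to the degree of $G_0$. Then some sublist packs into $G_0$ with a $3n^{-c}$-sparse leftover.

*Proof.* Remove the members successively using Lemma 12, obtaining regular $k$-graphs $G_i$. Put $d_i=d|G_i|/|G_0|$. Stop when $d_i\le2n^{-c}$ or $G_i$ is not $(d_i,\xi)$-typical. Before stopping there is always an unused member, by the degree sum.

Write $d_{i+1}=(1-q_i)d_i$. Then $n^{1-k}/k\le q_i=O(n^{c-1})$, so $d_i\ge n^{-c}$ throughout, and $\sum q_i=O(\log n)$.

Fix $\mathcal S$ of size $j\le t$, and put $X_i=|N_{G_i}(\mathcal S)|/d_i^j$. A vertex $v$ leaves the common neighbourhood when one of the $j$ edges $S+v$ is used. By Lemma 12 and inclusion–exclusion, this has conditional probability $jq_i+O(q_in^{-1/2})$. Before stopping, $X_i\le2n$, and therefore
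$$\mathbb E(X_{i+1}-X_i\mid\text{past})=O(q_in^{1/2}).$$

Each step removes $O(1)$ vertices from the common neighbourhood. Hence
$$|X_{i+1}-X_i|=O(n^{ct})=O(n^{0.01}),\qquad \mathbb E(|X_{i+1}-X_i|\mid\text{past})=O(q_in).$$
The total drift is $O(n^{1/2}\log n)$ and the total conditional variance is $O(n^{1.01}\log n)$. By Freedman's inequality, whp $|X_i-X_0|\le n^{3/4}$ for all $\mathcal S$ and all $i$ up to and including the stopping time.

So the final $G_i$ is $(d_i,\xi)$-typical with $d_i\le2n^{-c}$. It is therefore $3n^{-c}$-sparse. ∎

## 7. Proof of Theorem 2

Put
$$\theta=3n^{-c},\qquad p=n^{-c/(5kt)}.$$
Choose $\delta\le\xi/4$ so small that $n^{-\delta}\ge p^{1/(100kt)}$. Then
$$n^{-c}\le\theta\le \frac{p^{4kt}}{\log^4n},\qquad n^{-c}\le p^{1/3}\le\frac{d^{4kt}}{\log^4n}.$$
These are the inequalities needed in our applications of Lemma 9.

By Lemma 3, we may replace groups of the $F_i$ by their flexible unions. The new list has $\Omega(dn^{k-1})$ members. All are regular of degree between $1$ and $D$, and all but $O(1)$ are flexible.

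**Step 1: the reserve.** Keep each edge of $G$ independently with probability $p/d$. Whp this gives a $(p,\xi/2)$-typical, and hence $2p$-sparse, subgraph $R$.

Let $\mathcal F_1$ consist of the non-flexible members and $\lceil\sqrt\theta\,n^{k-1}\rceil$ flexible members. By Lemma 9 with no sites, some $R_1\subseteq R$ decomposes into $\mathcal F_1$. Thus $R_1$ is regular, and its degree is the total degree of $\mathcal F_1$. Put $R_0=R\setminus R_1$.

**Step 2: the absorber.** Take $(\Sigma,Z)$ from Lemma 10 for $R$ and $R_0$. Let $\mathcal F_2$ consist of $\lceil p^{1/6}n^{k-1}\rceil$ further flexible members. Apply Lemma 9 to $\Sigma$ and $\mathcal F_2$ in $G\setminus(R\cup Z)$, with sparseness parameter $p^{1/3}$. We obtain a $(d^t/\log n)$-sparse $A\subseteq G\setminus(R\cup Z)$ such that
$$A\cup Z\cup R'\text{ decomposes into }\mathcal F_2\quad\text{whenever }R'\subseteq R\text{ and }\deg R'=\deg R_0.\tag{9}$$

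**Step 3: most of the edges.** Let $G_0=G\setminus(A\cup Z\cup R)$. It is $(d,\xi/2)$-typical. By (9) with $R'=R_0$, the removed edges decompose into $\mathcal F_1$ and $\mathcal F_2$. So $G_0$ is regular, and its degree is the total degree of the other members.

Apply Lemma 13 to these members. It leaves a $\theta$-sparse regular $k$-graph $L$ and a list $\mathcal F_3$ of unused members whose total degree is the degree of $L$. In particular, $|\mathcal F_3|\le\theta n^{k-1}$.

**Step 4: covering the leftover.** Discard the provisional packing of $\mathcal F_1$ from Step 1. Regard the edges of $L$ as sites of order one, and apply Lemma 9 in $R$ to $\mathcal F_1\cup\mathcal F_3$. This gives $R_2\subseteq R$ such that $L\cup R_2$ decomposes into $\mathcal F_1\cup\mathcal F_3$. Subtracting the degree of $L$ shows that $\deg R_2=\deg R_1$.

**Step 5: absorption.** The uncovered edges are exactly $A\cup Z\cup(R\setminus R_2)$. Since $\deg(R\setminus R_2)=\deg R_0$, they decompose into $\mathcal F_2$ by (9). Every member has now been used once, and every edge of $G$ is covered once. ∎
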